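\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{A trichotomy for NIP expansions of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every NIP expansion of $(\Z,+)$ is of exactly one of three types: it defines the usual order; its Shelah expansion has a uniformly definable basis for a Hausdorff precompact group topology; or its definable subsets of $\Z$ are periodic up to sets of density zero, uniformly in families. Distal expansions are of one of the first two types. We also prove that every proper dp-minimal expansion of $(\Z,+)$ is Presburger arithmetic, defines a dense cyclic order, or defines a generalised valuation.
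\end{abstract}

\maketitle

\section{Introduction}

A recurring aim of model theory is to show that a combinatorial restriction on definable sets forces a structure to resemble one of a few classical examples. The best-known instance is Shelah's conjecture, which predicts that an infinite NIP field is separably closed, real closed, or non-trivially henselian. Johnson \cite{johnson} proved it for fields of finite dp-rank. This paper concerns the corresponding problem for the additive group of integers.

Within NIP, Simon \cite{simondistal} singled out the \emph{distal} structures, which have no stable part. Many of their combinatorial properties pass to reducts, so one wants to know which structures have distal expansions and what those expansions look like \cite{acgz}. The group $(\Z,+)$ is stable, and there are three standard ways to make it distal. One can add the usual order, a $p$-adic valuation \cite{aloufdelbee,clausen}, or the cyclic order $C_\alpha$ pulled back from $\R/\Z$ along $n\mapsto n\alpha$ for an irrational $\alpha$ \cite{tranwalsberg}. Tong \cite{tong} showed that the first method still works after naming a congruence-periodic sparse set, such as the powers of $2$, and Okura \cite{okura} removed the periodicity assumption. These results supply examples. We ask for a converse.

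\begin{question}\label{q:main}
What must be added to $(\Z,+)$ to make it distal? More generally, what kinds of NIP expansion does $(\Z,+)$ have?
\end{question}

Our answer requires no assumption on rank or on the language.

\begin{maintheorem*}[Theorem \ref{final}]
Let $\cZ$ be an NIP expansion of $(\Z,+)$. Exactly one of the following holds.
\begin{enumerate}
\item[\textup{(O)}] The usual order on $\Z$ is definable in $\cZ$.
\item[\textup{(T)}] There are a Hausdorff precompact group topology on $\Z$ and a formula of $\cZ^{\Sh}$ whose instances include a basis of neighbourhoods of $0$.
\item[\textup{(P)}] For every formula $\phi(x;y)$ with $|x|=1$, there is $n\geq1$ such that the family of instances of $\phi$ is essentially $n$-periodic.
\end{enumerate}
If $\cZ$ is distal, then \textup{(O)} or \textup{(T)} holds.
\end{maintheorem*}

Here $\cZ^{\Sh}$ is the \emph{Shelah expansion}, which names all externally definable sets. A group topology is \emph{precompact} if finitely many translates of each neighbourhood of $0$ cover the group. A family $\mathcal F$ of subsets of $\Z$ is \emph{essentially $n$-periodic} if there is a function $\varepsilon(L)\to0$ such that, for each $X\in\mathcal F$, some union $Q$ of cosets of $n\Z$ satisfies
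\[|(X\sd Q)\cap I|\leq\varepsilon(|I|)\,|I|\qquad\text{for all finite intervals }I.\]

The structures of Tong and Okura are of type (O). The cyclic orders and the valuations give structures of type (T). Stable expansions are of type (P), since (O) and (T) both produce an infinite chain of instances of one formula.

Our second result concerns dp-minimal expansions. Given positive integers $1=n_0<n_1<\cdots$ with $n_i\mid n_{i+1}$, the associated \emph{generalised valuation} is $v(x):=\sup\{i:n_i\mid x\}$. We call it definable if the relation $v(x)\leq v(y)$ is.

\begin{theorem*}[Theorem \ref{dpmin}]
Let $\cZ$ be a dp-minimal expansion of $(\Z,+)$. Exactly one of the following holds: $\cZ$ is interdefinable with $(\Z,+)$; $\cZ$ is interdefinable with $(\Z,<,+)$; $\cZ$ defines $C_\alpha$ for some irrational $\alpha$; $\cZ$ defines a generalised valuation.
\end{theorem*}

Let us place these results in the literature. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko \cite{adhms} asked whether every dp-minimal expansion of $(\Z,+)$ is a reduct of Presburger arithmetic. Counterexamples came from $p$-adic valuations \cite{aloufdelbee}, cyclic orders \cite{tranwalsberg} and generalised valuations \cite{clausen}. Walsberg \cite{walsberg} showed that cyclic orders and $p$-adic valuations have further dp-minimal expansions, so the last two cases of our second theorem cannot be strengthened to interdefinability.

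In the other direction, $(\Z,+)$ has no proper stable expansion of finite dp-rank \cite{conantpillay}, and $(\Z,<,+)$ has no proper expansion of finite dp-rank \cite{dolichgoodrick}. The closest earlier work is that of Alouf \cite{alouf} and of Alouf, Fornasiero and Kaplan \cite{afk}. Among other things, they show that a dp-minimal expansion whose monster model $G$ satisfies $G^{00}\neq G^0$ defines some $C_\alpha$. Our second theorem uses their results and settles the remaining case $G^{00}=G^0$. The Main Theorem does not depend on them. To our knowledge, no comparable statement was known for arbitrary NIP expansions, or for arbitrary distal ones.

Several ideas in the proofs come from elsewhere. The connection between independence and topological dynamics is developed in \cite{kerrli,csamenable}. That sets of finite VC-dimension are \emph{approximated} by Bohr sets is the theme of \cite{cpt}; our task is to define an order or a topology exactly. Teaching sets were applied to NIP theories by Bays, Kaplan and Simon \cite{bks}. The finiteness of a boundary in Section \ref{sec:dp} follows a familiar pattern from dp-minimal topology \cite{simonwalsberg}.

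We leave two questions open.

\begin{question}
Can $\cZ^{\Sh}$ be replaced by $\cZ$ in \textup{(T)}?
\end{question}

\begin{question}
Is every expansion of finite dp-rank and of type \textup{(P)} interdefinable with $(\Z,+)$?
\end{question}

\subsection*{Strategy of the proof and structure of the paper}
To a formula $\phi$ we attach the subshift $\Omega_\phi\subseteq\{0,1\}^\Z$ generated by its instances, and we sort the possibilities according to the minimal subshifts of $\Omega_\phi$. Section \ref{sec:prelim} sets this up.

Section \ref{sec:reduction} treats the case in which the minimal subshifts are periodic with a common period. Either the instances of $\phi$ are essentially periodic, or they can switch between long stretches of different periodic patterns. A switch may be blurred by noise at many scales. The key step, Lemma \ref{halfline}, shows that if all switches were blurred then $\phi$ would have the independence property. From a clean switch we define the order.

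Section \ref{sec:main} constructs a topology in the two remaining cases, where there is an infinite minimal subshift or there are infinitely many finite ones. It ends with the proof of the Main Theorem. Section \ref{sec:dp} deals with dp-minimal expansions.

\section{Preliminaries and basic facts}\label{sec:prelim}

\textbf{For the rest of the paper, fix an NIP expansion $\cZ$ of $(\Z,+)$.} `Definable' means definable in $\cZ$ with parameters. Intervals are intervals of integers, and $0\in\N$. In a partitioned formula $\phi(x;y)$ we always have $|x|=1$.

\subsection{NIP and distality}
An \emph{instance} of $\phi(x;y)$ is a set $\phi(\Z;b)$ with $b\in\Z^{|y|}$. If $b$ is allowed to come from an elementary extension, the set $\phi(\Z;b)\subseteq\Z$ is \emph{externally definable}. Such sets are exactly the pointwise limits of instances of $\phi$. Externally definable subsets of $\Z^m$ are defined similarly.

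A family of sets \emph{shatters} $F$ if its members cut out every subset of $F$. Its \emph{VC-dimension} is the supremum of the sizes of the finite sets it shatters. NIP says that the instances of each formula form a family of finite VC-dimension. Such a family has no arbitrarily large Boolean independent subfamilies. By the Sauer--Shelah lemma, it cuts out only polynomially many subsets of a finite set.

The next fact collects three standard results; see also \cite{guide}.

\begin{fact}\label{nipfacts}
\begin{enumerate}[(i)]
\item \textup{(Shelah \cite{shelah})} The structure $\cZ^{\Sh}$ is NIP and eliminates quantifiers.
\item \textup{(Honest definitions \cite{cshonest})} If $X\subseteq\Z$ is externally definable, there is a formula $\psi(x;z)$ such that, for every finite $F\subseteq X$, some instance $Y$ of $\psi$ satisfies $F\subseteq Y\subseteq X$.
\item \textup{(Baldwin--Saxl \cite{baldwinsaxl})} For every definable family of subgroups there is $k$ such that each finite intersection of members is an intersection of at most $k$ members.
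\end{enumerate}
\end{fact}

We also need two combinatorial results.

\begin{fact}\label{vcfacts}
Let $\mathcal F$ be a non-empty family of subsets of $\Z$ of VC-dimension at most $d$, and let $F\subseteq\Z$ be finite and non-empty.
\begin{enumerate}[(i)]
\item \textup{(Vapnik--Chervonenkis \cite{vc})} For $\delta>0$ there are $a_1,\dots,a_k\in F$, with $k$ depending only on $d$ and $\delta$, such that for all $X\in\mathcal F$,
\[\left|\frac{|\{i:a_i\in X\}|}{k}-\frac{|X\cap F|}{|F|}\right|\leq\delta.\]
\item \textup{(Teaching sets \cite{cct})} There are $Y\in\mathcal F$ and $F'\subseteq F$, with $|F'|$ bounded in terms of $d$ alone, such that every member of $\mathcal F$ that agrees with $Y$ on $F'$ agrees with $Y$ on $F$.
\end{enumerate}
\end{fact}

We use distality only through the existence of a strong honest definition \cite{csdistal} for the formula $x=y$. This gives the following.

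\begin{fact}\label{distalfact}
If $\cZ$ is distal, there is a formula $\psi(x;z)$ such that, for every finite $B\subseteq\Z$ with $|B|\geq2$, the set $\Z\setminus B$ is a finite union of instances of $\psi$.
\end{fact}

\subsection{Subshifts}
We identify subsets of $\Z$ with points of $\{0,1\}^\Z$, and write $(T^tX)(j):=X(j+t)$. A \emph{subshift} is a non-empty closed set $\Omega\subseteq\{0,1\}^\Z$ with $T\Omega=\Omega$. Its \emph{words} are the finite blocks of consecutive symbols occurring in its points. We write $0^s,1^s$ for the constant words of length $s$, and $\mathbf 0,\mathbf 1$ for the constant points.

Every subshift contains a \emph{minimal} subshift, and distinct minimal subshifts are disjoint. The points of minimal subshifts are the \emph{uniformly recurrent} points: every word that occurs in them occurs with bounded gaps. A minimal subshift is finite if and only if it is the orbit of a periodic point.

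\begin{lemma}\label{compactness}
Let $\Omega$ be a subshift and $\ell\geq1$. Every sufficiently long word of $\Omega$ contains a word of length $\ell$ belonging to a minimal subshift of $\Omega$.
\end{lemma}
\begin{proof}
Otherwise, by compactness, some point of $\Omega$ contains no such word. But the orbit closure of that point contains a minimal subshift.
\end{proof}

\begin{defn}
For a formula $\phi(x;y)$, let $\Omega_\phi$ be the closure of the set of translates of instances of $\phi$. A \emph{subshift of $\cZ$} is a subshift contained in some $\Omega_\phi$.
\end{defn}

Since $\phi(x+u;y)$ is NIP, a subshift of $\cZ$ has finite VC-dimension. Its points are externally definable.

We shall use two operations on a subshift $\Omega$. For a clopen set $A\subseteq\{0,1\}^\Z$ and for $n\geq1$, put
\[X_A:=\{t:T^tX\in A\},\qquad \Omega_A:=\{X_A:X\in\Omega\},\qquad \Omega^{(n)}:=\{(X(nj))_{j\in\Z}:X\in\Omega\}.\]
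If $\Omega\subseteq\Omega_\phi$, then $\Omega_A$ and $\Omega^{(n)}$ are again subshifts of $\cZ$: use a Boolean combination of formulas $\phi(x+i;y)$ for the first, and $\phi(nx+u;y)$ for the second. The map $X\mapsto X_A$ is continuous and commutes with $T$, so the minimal subshifts of $\Omega_A$ are the images of those of $\Omega$.

\begin{example}
For the formula $x>y$, the subshift consists of half-lines together with $\mathbf 0$ and $\mathbf 1$. For arcs of $C_\alpha$, it has infinite minimal subshifts. For balls of a $p$-adic valuation, it has infinitely many finite minimal subshifts.
\end{example}

\begin{lemma}\label{independent}
Let $\mathcal F\subseteq\{0,1\}^\Z$ have finite VC-dimension. There is $s$ such that no member of $\mathcal F$ contains both $0^s$ and $1^s$ with bounded gaps.
\end{lemma}
\begin{proof}
Suppose not. Put $s_1:=1$, and recursively choose $X_j\in\mathcal F$ and $s_{j+1}$ such that every word of length $s_{j+1}$ in $X_j$ contains both $0^{s_j}$ and $1^{s_j}$. Given $\sigma\in\{0,1\}^m$, we can choose intervals $I_m\supseteq\cdots\supseteq I_1$ such that $|I_j|=s_j$ and $X_j$ has constant value $\sigma_j$ on $I_j$. So $X_1,\dots,X_m$ are Boolean independent for every $m$, a contradiction.
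\end{proof}

\section{Reduction to minimal subshifts}\label{sec:reduction}

The aim of this section is the following theorem. It says that, in the absence of the order, periodicity of the minimal subshifts passes to the whole subshift.

\begin{theorem}\label{periodic}
Suppose that $<$ is not definable. Let $\Omega$ be a subshift of $\cZ$ all of whose minimal subshifts consist of $n$-periodic points. Then $\Omega$ is essentially $n$-periodic.
\end{theorem}

The main work is in the case $n=1$.

\begin{defn}
A subshift is \emph{flat} if its minimal subshifts are among $\{\mathbf 0\}$ and $\{\mathbf 1\}$. It is \emph{mixed} if, for every $s$, it has a point containing both $0^s$ and $1^s$.
\end{defn}

By Lemma \ref{compactness}, a subshift is flat if and only if there is a function $S$ such that
\begin{equation}\tag{$\ast$}\label{runs}
\text{every word of length }S(s)\text{ contains }0^s\text{ or }1^s.
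\end{equation}

Our first goal is the following proposition.

\begin{prop}\label{order}
If some subshift of $\cZ$ is flat and mixed, then $<$ is definable.
\end{prop}

It rests on a lemma about subshifts. We compare occurrences of words by their starting positions.

\begin{lemma}\label{halfline}
Let $\Sigma$ be a flat, mixed subshift of finite VC-dimension. There are $s\geq1$ and $X\in\Sigma$ such that both $0^s$ and $1^s$ occur in $X$, and all occurrences of one lie to the left of all occurrences of the other.
\end{lemma}

The idea is to shrink $\Sigma$ until every sufficiently long switch between $0$ and $1$ forces any given word to appear. If switches occur in both directions, each word then appears once with a distant past of zeros and once with a distant past of ones. This lets us enlarge any shattered set.

\begin{proof}
Fix $S$ as in \eqref{runs}. Suppose a point of $\Sigma$ contains both $0^s$ and $1^s$, and take a closest pair of such occurrences. No constant word of length $s$ starts strictly between them, so their starting positions differ by at most $S(s)$. Hence a subshift of $\Sigma$ is mixed if and only if, for every $s$, it meets the clopen set of points containing both $0^s$ and $1^s$ within $[0,S(s)+s)$. By compactness and Zorn's lemma, we may assume that no proper subshift of $\Sigma$ is mixed.

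Let $w$ be a word of $\Sigma$. The points of $\Sigma$ avoiding $w$ form a proper subshift or the empty set. Therefore:
\begin{equation}\tag{1}\label{forces}
\text{for all large $s$, every point of $\Sigma$ containing both $0^s$ and $1^s$ contains $w$.}
\end{equation}

Suppose the lemma fails. Then, for every $s$, a point of $\Sigma$ that contains both $0^s$ and $1^s$ contains them in both orders. We claim that, for every $s$ and each $e\in\{0,1\}$, there is $X^e\in\Sigma$ such that
\begin{equation}\tag{2}\label{past}
\text{$X^e$ contains $0^s$ and $1^s$, but no occurrence of $(1-e)^s$ starts at a negative position.}
\end{equation}
Indeed, for $R\geq s$, take a point in which $e^R$ occurs to the left of $(1-e)^R$. Shift it so that the first occurrence of $(1-e)^s$ after this $e^R$ starts at $0$. No occurrence of $(1-e)^s$ then starts in $[-R,0)$. Let $X^e$ be an accumulation point of these points as $R\to\infty$. It has $(1-e)^s$ at $0$ and at no negative position, and by \eqref{runs} it also contains $e^s$. This proves the claim.

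Now let $F$ be a finite set shattered by $\Sigma$. For each $\sigma\in\{0,1\}^F$, choose a word $w_\sigma$ of $\Sigma$, indexed by an interval containing $F$, that restricts to $\sigma$. Choose $s$ so that \eqref{forces} applies to all the $w_\sigma$, and take $X^0,X^1$ as in \eqref{past}. Both points contain every $w_\sigma$. So there are integers $t(e,\sigma)$ such that $T^{t(e,\sigma)}X^e$ restricts to $\sigma$ on $F$. Let $D$ bound their absolute values, and put $\ell:=\max\{s,2D+1\}$.

By \eqref{runs}, $X^1$ is constant on some interval of negative integers of length $S(\ell)$, and $X^0$ is constant on a subinterval of length $\ell$. By \eqref{past}, the two constant values are $1$ and $0$ respectively. Thus there is $h$ such that $X^e$ has constant value $e$ on $[h-D,h+D]$ for both $e$. The point $T^{t(e,\sigma)}X^e$ restricts to $\sigma$ on $F$ and takes the value $e$ at $h$. Hence $h\notin F$, and $F\cup\{h\}$ is shattered. Starting from $F=\emptyset$, we contradict the finiteness of the VC-dimension.
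\end{proof}

\begin{proof}[Proof of Proposition \ref{order}]
Take $X$ and $s$ from Lemma \ref{halfline}. The set $X$ is externally definable. Replacing it by $-X$ if necessary, we may assume that the occurrences of $0^s$ lie to the left of those of $1^s$. Then
\[Y:=\{t:[t,t+s)\subseteq X\}\]
is bounded below. By \eqref{runs}, it meets every interval of length $S(s)$ that lies far enough to the right. So $Y+[0,S(s)]$ differs from $\N$ by a finite set, and $\N$ is externally definable.

By Fact \ref{nipfacts}(ii), there is a formula which, for every $L\in\N$, has an instance $W$ with $[0,L]\subseteq W\subseteq\N$. We have $W\cap(L-W)=[0,L]$. So there is a definable family $\mathcal J$ containing all the intervals $[0,L]$.

Call $J\in\mathcal J$ \emph{good} if $J-J\neq\Z$ and $x-1\in J$ for all $x\in J\setminus\{0\}$. This is a first-order condition, and each $[0,L]$ is good. A good set has no negative element, since it would then contain a half-line and satisfy $J-J=\Z$. So $\N$ is the union of the good members of $\mathcal J$, and is definable.
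\end{proof}

Our second goal is to turn the absence of long constant words into a density estimate.

\begin{lemma}\label{sparse}
Let $\Sigma$ be a subshift of finite VC-dimension whose only minimal subshift is $\{\mathbf 0\}$, and let $\delta>0$. In every sufficiently long word of $\Sigma$, the proportion of ones is less than $\delta$.
\end{lemma}
\begin{proof}
Let $k$ be given by Fact \ref{vcfacts}(i) for $\Sigma$ and the error $\delta/4$. By Lemma \ref{compactness}, there is a function $S$ such that every word of length $S(s)$ contains $0^s$. Let $R:=S(S(\cdots S(1)\cdots))$, with $k$ iterations. By passing to nested intervals, we see that any $k$ points of $\Sigma$ have a common zero in $[0,R)$.

Suppose that $L\geq2R/\delta$ and that $X\in\Sigma$ has at least $\delta L$ ones in $[0,L)$. Choose $a_1,\dots,a_k\in[0,L)$ by Fact \ref{vcfacts}(i). For $0\leq t<R$, the point $T^tX$ has at least $\delta L/2$ ones in $[0,L)$, so $X(t+a_i)=1$ for some $i$. Thus $T^{a_1}X,\dots,T^{a_k}X$ have no common zero in $[0,R)$, a contradiction.
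\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
Let $\Sigma:=\Omega^{(n)}$. By Lemma \ref{compactness}, every long word of $\Omega$ contains an $n$-periodic word of length $ns$. So $\Sigma$ satisfies \eqref{runs}, and is flat. By Proposition \ref{order}, it is not mixed. Hence, for some $s$, we have $\Sigma=\Sigma_0\cup\Sigma_1$, where $\Sigma_e$ consists of the points avoiding $(1-e)^s$.

If $\Sigma_e$ is non-empty, its only minimal subshift is the constant point with value $e$. By Lemma \ref{sparse}, with the symbols exchanged when $e=1$, the proportion of symbols different from $e$ in its words tends to $0$ uniformly as their length grows.

For $X\in\Omega$ and $0\leq r<n$, the point $(X(nj+r))_{j\in\Z}$ lies in $\Sigma$. Let $Q$ be the union of the cosets $r+n\Z$ for which it lies in $\Sigma_1$. Then $X\sd Q$ satisfies the required estimate, uniformly in $X$.
\end{proof}

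\section{Construction of the topology}\label{sec:main}

We now treat the two cases not covered by Theorem \ref{periodic}, beginning with an infinite minimal subshift.

A dynamical system is \emph{null} if its topological sequence entropy is zero along every sequence. A subshift of finite VC-dimension is null, since the number of its patterns on $m$ translates of a fixed interval is polynomial in $m$. Huang, Li, Shao and Ye \cite{hlsy} proved that a minimal null system is an almost one-to-one extension of an equicontinuous one. For subshifts this gives the following.

\begin{fact}\label{null}
Let $M$ be a minimal subshift of finite VC-dimension, and let $X\in M$. There are a compact metrisable abelian group $K$, a homomorphism $\iota:\Z\to K$ with dense image, and a continuous surjection $\pi:M\to K$ such that $\pi(T^tX)=\iota(t)$ for all $t$ and some fibre of $\pi$ is a single point.
\end{fact}

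By minimality, the one-point fibres are dense in $M$, and they lie over a dense subset of $K$. Since $\pi$ is a closed map, every non-empty open subset of $M$ contains $\pi^{-1}(O)$ for some non-empty open $O\subseteq K$.

\begin{prop}\label{aperiodic}
In Fact \ref{null}, suppose that $M$ is infinite. Then $K$ is infinite, and $\iota$ induces a Hausdorff precompact group topology on $\Z$. For some $k$, this topology has a basis of neighbourhoods of $0$ each of which is an intersection of at most $k$ translates of $X$ and $\Z\setminus X$.
\end{prop}
\begin{proof}
If $K$ were finite, a one-point fibre would be an isolated point of $M$, and $M$ would be finite by minimality. So $K$ is infinite and $\iota$ is injective. This proves the first assertion.

Let $N$ be a neighbourhood of $0$ in $K$. By uniform continuity, there is a non-empty finite $F\subseteq\Z$ such that $\pi(Y)-\pi(Y')\in N$ whenever $Y,Y'\in M$ agree on $F$. Apply Fact \ref{vcfacts}(ii) to $M$ and $F$. We obtain a non-empty open set $A\subseteq M$, defined by prescribing at most $k$ coordinates, whose points all agree on $F$. Here $k$ depends only on $M$.

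Choose a non-empty open $O\subseteq K$ with $\pi^{-1}(O)\subseteq A$, and $a\in\Z$ with $\iota(a)\in O$. The set
\[V:=\{t:T^{a+t}X\in A\}\]
is an intersection of at most $k$ translates of $X$ and $\Z\setminus X$. It contains $\iota^{-1}(O-\iota(a))$, so it is a neighbourhood of $0$. If $t\in V$, then $T^{a+t}X$ and $T^aX$ both lie in $A$, so $\iota(t)\in N$.
\end{proof}

Next suppose that there are infinitely many minimal subshifts, all finite. Their points need only be externally definable, but we shall recover infinitely many of them with parameters in $\Z$. Call a minimal subshift of $\Omega$ \emph{isolated} if it has a word that occurs in no other minimal subshift of $\Omega$.

\begin{lemma}\label{isolated}
Let $\Omega$ be a subshift of $\cZ$ with infinitely many minimal subshifts, all finite. Then infinitely many of them are isolated.
\end{lemma}
\begin{proof}
Suppose not. Two distinct minimal subshifts share no sufficiently long word. So there is a word $w_0$ that occurs in some minimal subshift but in no isolated one. If a word $w$ contains $w_0$ and occurs in a minimal subshift $P$, then it occurs in infinitely many, since otherwise a long word of $P$ containing $w$ would isolate $P$.

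We construct words $w_1,w_2,\dots$, each containing the previous one and occurring in a minimal subshift. Given $w_j$, choose a minimal subshift $P_j$ that contains $w_j$ and has least period $n>j$. Let $A$ be the set of points in which an occurrence of $w_j$ starts in $[0,n)$. Then $Y_A=\mathbf 1$ for all $Y\in P_j$. By Lemma \ref{independent} applied to $\Omega_A$, there is $s$ such that $Y_A$ does not contain both $0^s$ and $1^s$ for any uniformly recurrent $Y\in\Omega$.

Let $w_{j+1}$ be a word of $P_j$ so long that it contains $w_j$, has no period at most $j$, and forces $Y_A$ to contain $1^s$ whenever it occurs in $Y$. If $Y\in\Omega$ is uniformly recurrent and contains $w_{j+1}$, then $Y_A$ avoids $0^s$. So every word of $Y$ of length $R_j:=s+n+|w_j|$ contains $w_j$.

Choose $Y_i\in P_i$ for each $i$, and let $Y$ be an accumulation point of $(Y_i)$. Since $P_i$ contains $w_{j+1}$ for all $i\geq j$, every word of $Y$ of length $R_j$ contains $w_j$. A minimal subshift in the orbit closure of $Y$ therefore contains every $w_j$, and so cannot be finite. This is a contradiction.
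\end{proof}

\begin{prop}\label{subgroups}
Suppose that $<$ is not definable and that $\Omega_\phi$ has infinitely many minimal subshifts, all finite. Then some definable family contains infinitely many subgroups of $\Z$.
\end{prop}
\begin{proof}
Let $P$ be a minimal subshift of $\Omega_\phi$ isolated by a word $w$, and let $n$ be its least period. By Lemma \ref{isolated}, it suffices to define $n\Z$ by an instance of a formula that depends only on $\phi$.

Let $A$ be the set of points in which an occurrence of $w$ starts in $[0,n)$. The map $Y\mapsto Y_A$ sends $P$ to $\{\mathbf 1\}$ and every other minimal subshift to $\{\mathbf 0\}$. So $(\Omega_\phi)_A$ is flat. By Proposition \ref{order}, there is $s$ such that none of its points contains both $0^s$ and $1^s$.

Every word of $P$ occurs in an instance of $\phi$. So there is an instance $X$ such that $X_A$ contains $1^s$, and hence avoids $0^s$. Then $w$ occurs in $X$ with bounded gaps, and $P$ is the only minimal subshift in the orbit closure of $X$. Apply Theorem \ref{periodic} to this orbit closure. We obtain an $n$-periodic set $Q$ such that $X\sd Q$ has density tending to $0$ uniformly on long intervals. In particular, $X$ and $Q$ agree on arbitrarily long intervals. So $Q\in P$, and $Q$ has least period $n$.

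Choose $L$ so large that, for every $t$, we have $X(t+nj)=Q(t)$ for at least $4L/5$ of the $j\in[0,L)$. Apply Fact \ref{vcfacts}(i) to $\Omega_\phi$ and the set $\{0,n,\dots,(L-1)n\}$, with error $1/5$. This gives $a_1,\dots,a_k$, with $k$ depending only on $\phi$, such that
\[Q=\{t:t+a_i\in X\text{ for more than half of the }i\}.\]
Finally, $n\Z=\{g:Q+g=Q\}$.
\end{proof}

\begin{theorem}\label{final}
Exactly one of \textup{(O)}, \textup{(T)} and \textup{(P)} holds for $\cZ$. If $\cZ$ is distal, then \textup{(P)} fails.
\end{theorem}
\begin{proof}
Suppose that (O) fails. If some $\Omega_\phi$ has an infinite minimal subshift, then Proposition \ref{aperiodic} gives (T), since the points of $\Omega_\phi$ are definable in $\cZ^{\Sh}$. So assume that all minimal subshifts of all $\Omega_\phi$ are finite.

If some $\Omega_\phi$ has infinitely many minimal subshifts, Proposition \ref{subgroups} gives a definable family of infinitely many non-zero subgroups. By Fact \ref{nipfacts}(iii), their finite intersections are instances of one formula. These intersections form a basis at $0$ for a Hausdorff precompact group topology, so (T) holds. Otherwise, the minimal subshifts of each $\Omega_\phi$ have a common period, and Theorem \ref{periodic} gives (P).

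We now show that the cases are exclusive. Clearly (O) and (P) are incompatible. Suppose that (T) holds. For every $s$ there is a basic neighbourhood $V_s$ with $(V_s-V_s)\cap[-2s,2s]=\{0\}$, and $V_s$ has bounded gaps by precompactness. If (O) also held, the sets $V_s+[0,s)$ would be instances of one formula of $\cZ^{\Sh}$. But $V_s+[0,s)$ contains both $0^s$ and $1^s$ with bounded gaps, contrary to Fact \ref{nipfacts}(i) and Lemma \ref{independent}.

By quantifier elimination in $\cZ^{\Sh}$, the sets $V_s$ all lie in a single $\Omega_\phi$. Essential $n$-periodicity passes to translates and pointwise limits. So if (P) held, then for some $n$ every $V_s$ would have a density in $\frac1n\Z$. But $V_n$ has positive lower density and upper density at most $1/(2n)$.

Finally, suppose that $\cZ$ is distal and satisfies (P). Take $\psi$ from Fact \ref{distalfact}, and let $n$ and $\varepsilon$ witness (P) for $\psi$. For $L\geq2$, the set $\Z\setminus[1,L]$ is a finite union of instances of $\psi$. One of these does not have density zero, so its periodic approximation $Q$ is non-empty. That instance has at least $\lfloor L/n\rfloor-\varepsilon(L)L$ elements in $[1,L]$. This number is positive for large $L$, a contradiction.
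\end{proof}

\section{The dp-minimal case}\label{sec:dp}

\textbf{From now on, assume that $\cZ$ is dp-minimal.} This means that, of any two mutually indiscernible sequences, at least one remains indiscernible over any given singleton. By Ramsey's theorem and compactness, it has the following consequence.
\begin{enumerate}
\item[(D)] For any two definable families of subsets of $\Z$, there is $m$ such that no members $A_1,\dots,A_m$ of the first and $B_1,\dots,B_m$ of the second satisfy
\[(A_i\setminus A_{i'})\cap(B_j\setminus B_{j'})\neq\emptyset\qquad\text{for all }i<i'\text{ and }j<j'.\]
\end{enumerate}

Let $G$ be a monster model of the theory of $\cZ$. As usual, $G^{00}$ is its smallest type-definable subgroup of bounded index, and $G^0$ is the intersection of its definable subgroups of finite index. We use the following known results.

\begin{fact}\label{dpfacts}
\begin{enumerate}[(i)]
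\item \textup{\cite{conantpillay}} If $\cZ$ is stable, it is interdefinable with $(\Z,+)$.
\item \textup{\cite{dolichgoodrick}} If $\cZ$ defines $<$, it is interdefinable with $(\Z,<,+)$.
\item \textup{\cite{alouf,afk}} If $\cZ$ is not interdefinable with $(\Z,<,+)$, then it eliminates $\exists^\infty$, and every infinite definable subset of $\Z$ has bounded gaps.
\item \textup{\cite{afk}} If $G^{00}\neq G^0$, then $\cZ$ defines $C_\alpha$ for some irrational $\alpha$.
\end{enumerate}
\end{fact}

We first reduce the construction of a valuation to that of a family of subgroups.

\begin{lemma}\label{valuation}
If some definable family contains infinitely many subgroups of $\Z$, then $\cZ$ defines a generalised valuation.
\end{lemma}
\begin{proof}
Restrict the family to those members that are non-zero subgroups, and write it as $\{m\Z:m\in I\}$ with $I$ an infinite set of positive integers. For members $H$ and $H'$, a coset of $H'$ represented in $H$ meets every coset of $H$ represented in $H'$. So by (D) there is $k$ such that always
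\[\min\{u,u'\}\leq k,\qquad\text{where }u:=[H':H\cap H']\text{ and }u':=[H:H\cap H'].\]
If $H=m\Z$ and $H'=m'\Z$, then $u=m/\gcd(m,m')$ and $u'=m'/\gcd(m,m')$. Hence $m\leq m'$ if and only if, for every $j\leq k$, $u'\leq j$ implies $u\leq j$. This is a first-order condition on the parameters of $H$ and $H'$. Moreover, $m\leq m'$ implies $u\leq k$, and so $m\mid k!\,m'$.

For $m\in I$, let $d_m:=\gcd\{m'\in I:m'\geq m\}$. Then $d_m\mid m$ and $m\mid k!\,d_m$. So $d_m\to\infty$, and the groups $d_m\Z$ form an infinite descending chain. The group $d_m\Z$ is the intersection of those groups
\[\{x:jx\in m\Z\},\qquad j\mid k!,\]
that contain $m'\Z$ for all $m'\in I$ with $m'\geq m$; indeed, $j=m/d_m$ gives $d_m\Z$ itself. So the chain is a definable family. For the associated generalised valuation, $v(x)\leq v(y)$ holds if and only if every member of the chain that contains $x$ contains $y$.
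\end{proof}

The main step is the next proposition. We shall show that $X$ has only finitely many boundary points in $K$, and then remove them by taking a difference set.

\begin{prop}\label{profinite}
Let $X$ be a definable, uniformly recurrent, non-periodic set. Let $M$ be its orbit closure, and let $K,\iota,\pi$ be as in Fact \ref{null}. If $K$ is profinite, then some definable family contains infinitely many subgroups of $\Z$.
\end{prop}
\begin{proof}
For $C\subseteq K$, write $[C]:=\iota^{-1}(C)$. If $C$ is clopen, then $[C]$ is periodic and so definable. For $Y\subseteq\Z$, let $\overline Y$ be the closure of $\iota(Y)$, and put $\partial Y:=\overline Y\cap\overline{\Z\setminus Y}$. Thus $\xi\notin\partial Y$ if and only if $Y$ is constant on $[N]$ for some neighbourhood $N$ of $\xi$. The letter $H$, with or without decoration, will denote an open subgroup of $K$.

The closed set $\partial X$ is non-empty, as $X$ is not periodic. The fibre of $\pi$ over a point of $\partial X$ contains points with both values at the coordinate $0$. Since one-point fibres lie over a dense set, $\partial X$ is nowhere dense.

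\medskip\noindent\emph{Step 1. Let $\xi\in\partial X$ and $C:=[\xi+H]$. Then}
\begin{equation}\tag{3}\label{cross}
[H]\setminus\{0\}\subseteq(C\cap X)-(C\setminus X).
\end{equation}
Suppose that $h\in[H]\setminus\{0\}$ is not in the right-hand side. Then $C\setminus X$ is closed under adding $h$, and $C\cap X$ is closed under subtracting $h$. The closure of either semigroup $\iota(\pm h\N)$ is the subgroup $hK$, which is open because its index is at most $|h|$. Both $\overline{C\setminus X}$ and $\overline{C\cap X}$ contain $\xi$, so both contain $\xi+hK$. This contradicts the fact that $\partial X$ is nowhere dense.

\medskip\noindent\emph{Step 2. The set $\partial X$ is finite.}
Let $\xi_1,\dots,\xi_m\in\partial X$ be distinct, and choose $H'$ so that they lie in distinct cosets of $H'$. By Proposition \ref{aperiodic}, there are $H$ and an instance $V$ of a fixed formula with $[H]\subseteq V\subseteq[H']$. Put $C_i:=[\xi_i+H]$, pick $b_i\in C_i$, and let $A_i:=b_i+V$. The sets $A_i$ are pairwise disjoint, and $C_i\subseteq A_i$.

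We choose $h_j\in[H]\setminus\{0\}$ and $a_{1j},\dots,a_{mj}$ by recursion on $j\leq m$. Since $X$ is uniformly recurrent and $\pi$ is continuous, there is $h_j\in[H]\setminus\{0\}$ such that $X(a+h_j)=X(a)$ for all the previously chosen points $a=a_{ij'}$. By \eqref{cross}, there is $a_{ij}\in C_i$ with $X(a_{ij}+h_j)\neq X(a_{ij})$.

Let $B_j:=X\sd(X-h_j)$. Then $a_{ij}\in(A_i\setminus A_{i'})\cap(B_j\setminus B_{j'})$ whenever $i<i'$ and $j<j'$. So $m$ is bounded by (D).

\medskip\noindent\emph{Step 3. A definable family of periodic sets.}
Fix $\xi\in\partial X$ and $H_0$ with $(\xi+H_0)\cap\partial X=\{\xi\}$. The definable set $U:=X\cap[\xi+H_0]$ has $\partial U=\{\xi\}$. For $g\in\Z\setminus\{0\}$, put
\[S_g:=U\sd(U+g),\qquad D_g:=(S_g-S_g)\cup\{g,-g\}.\]
We claim that $D_g$ is periodic. Write $S:=S_g$ and $E:=\overline S-\overline S$. We have $\partial S=\{\xi,\xi+\iota(g)\}$, so $\iota(D_g)\subseteq E$. It suffices to show that every $\eta\in E$ has an open neighbourhood $N$ with $[N]\subseteq D_g$. For then $N\subseteq E$ by density, so the compact set $E$ is open and $D_g=[E]$.

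Write $\eta=\beta-\gamma$ with $\beta,\gamma\in\overline S$. If $\beta\notin\partial S$, then $[\beta+H]\subseteq S$ for some $H$. As $S$ meets $[\gamma+H]$, we get $[\eta+H]\subseteq S-S$. The case $\gamma\notin\partial S$ is symmetric.

Otherwise $\beta=\xi+\iota(e)$ and $\gamma=\xi+\iota(e')$ with $e,e'\in\{0,g\}$. Take $H\subseteq H_0$ so small that, with $C:=[\xi+H]$, the set $U+g$ is constant on $C$ and the set $U$ is constant on $C+g$. Then
\[S\cap(C+e)=Y+e,\qquad S\cap(C+e')=Y'+e',\]
where each of $Y,Y'$ is $C\cap X$ or $C\setminus X$. If $Y\neq Y'$, then \eqref{cross} gives $Y-Y'\supseteq[H]\setminus\{0\}$. Since $e-e'\in D_g$, we get $[\eta+H]\subseteq D_g$.

Suppose instead that $Y=Y'$. This set is the non-empty set of times at which the orbit of $X$ visits a clopen subset of $M$, so it is infinite. Choose $a\in Y$ with $\iota(a)\neq\xi$. Then $\iota(a)\notin\partial X$, so $a+[H']\subseteq Y$ for some $H'$. Hence $[H']\subseteq Y-Y'$, and $[\eta+H']\subseteq D_g$. This proves the claim.

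\medskip\noindent\emph{Step 4. The subgroups.}
The groups $\Gamma_g:=\{h:D_g+h=D_g\}$ form a definable family. They are non-zero by Step 3, and $\Gamma_g\subseteq D_g$ because $0\in D_g$.

Fix $H$. By compactness, there is $H'\subseteq H$ such that $U$ is constant on $[C]$ for every coset $C$ of $H'$ outside $\xi+H$. For non-zero $g\in[H']$, we then have $S_g\subseteq[\xi+H]$, and so $\Gamma_g\subseteq D_g\subseteq[H]$. Since $K$ is infinite, the groups $\Gamma_g$ have unbounded index.
\end{proof}

\begin{theorem}\label{dpmin}
Exactly one of the following holds.
\begin{enumerate}[(i)]
\item $\cZ$ is interdefinable with $(\Z,+)$.
\item $\cZ$ is interdefinable with $(\Z,<,+)$.
\item $\cZ$ defines $C_\alpha$ for some irrational $\alpha$.
\item $\cZ$ defines a generalised valuation.
\end{enumerate}
\end{theorem}
\begin{proof}
Case (i) is of type (P), case (ii) is of type (O), and cases (iii) and (iv) are of type (T). Cases (iii) and (iv) are incompatible by (D), since every non-degenerate arc of $C_\alpha$ meets every coset of every non-zero subgroup. So, by Theorem \ref{final}, at most one case holds.

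Suppose that (ii) fails, so that Fact \ref{dpfacts}(iii) applies. By Fact \ref{nipfacts}(ii) and elimination of $\exists^\infty$, every infinite externally definable subset of $\Z$ has an infinite definable subset. It therefore has bounded gaps.

Let $X\subseteq\Z$ be definable. By the Auslander--Ellis theorem \cite[Chapter 8]{furstenberg}, the orbit closure of $X$ contains a uniformly recurrent point $Y$ that agrees with $X$ on arbitrarily long intervals. The set $X\sd Y$ is externally definable and has unbounded gaps, so it is finite. Thus every definable subset of $\Z$ differs by a finite set from a definable uniformly recurrent set.

Suppose first that some definable uniformly recurrent set $X$ is not periodic. Let $M$ be its orbit closure, and take $K,\iota,\pi$ from Fact \ref{null}. If $G^{00}\neq G^0$, then (iii) holds by Fact \ref{dpfacts}(iv), so assume that $G^{00}=G^0$. Given disjoint closed subsets of $K$, their preimages under $\pi$ are separated by a clopen set $A$. Their preimages under $\iota$ are then separated by the definable set $X_A$. A compactification with this separation property is a continuous quotient of $G/G^{00}$ \cite{gpp}. As $G/G^0$ is profinite, so is $K$. Now Proposition \ref{profinite} and Lemma \ref{valuation} give (iv).

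It remains to consider the case in which every definable $X\subseteq\Z$ differs by a finite set from a periodic set. The stabiliser of that periodic set is
\[\{g:X\sd(X+g)\text{ is finite}\},\]
which is definable uniformly in $X$ by elimination of $\exists^\infty$. If the instances of some formula give infinitely many stabilisers, then Lemma \ref{valuation} gives (iv).

Otherwise, for each $\phi(x;y)$, only finitely many periodic sets arise. By elimination of $\exists^\infty$ again, each instance of $\phi$ differs from one of them in a bounded number of points. Such a formula cannot have the order property. As this holds for all $\phi(x;y)$ with $|x|=1$, the structure $\cZ$ is stable, and (i) follows from Fact \ref{dpfacts}(i).
\end{proof}

\end{document}
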